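\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\restatedname}{}
\newtheorem*{restated}{\restatedname}
\newenvironment{restate}[2]{\renewcommand{\restatedname}{#1~\ref{#2}}\begin{restated}}{\end{restated}}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=(\arabic*)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
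\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bG}{\mathbf{G}}

\title{Logarithmic mixing of random Cayley graphs over $p$-adic chain rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\OO$ be the ring of integers of a $p$-adic field and $\OO_r=\OO/\mathfrak p^r$; the main example is $\Z/p^r$ with $p$ fixed. We prove that for almost every generating pair of $SL_d(\OO)$, the random walk on $SL_d(\OO_r)$ mixes in total variation in $O(r)$ steps. This is logarithmic in the order of the group, and hence optimal. The result holds for all $d\ge3$, and for $d=2$ over $\Z_p$. It was known for generators with algebraic entries, whereas for random generators the known bounds were higher powers of $r$. In particular, two random matrices turn every level of the free projective geometry over $\OO_r$ into a $4$-regular graph with logarithmic mixing time. The main tool is a projection theorem for $p$-adic polynomials of unbounded degree which assumes no transversality.
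\end{abstract}

\section{Introduction}\label{sec:1}

The free submodules of $\OO_r^{\,d}$, where $\OO_r$ is a finite chain ring, form the \emph{free projective geometry} $\PP^{d-1}_{fr}(\OO_r)$, a geodesic sphere in the building of $PGL_d$ \cite{KP22}. Its spectrum was studied in \cite{LP25}, and was reduced to explicit blocks in \cite{Lav26} by means of the representations of $GL_d(\OO_r)$. The interest in these graphs comes from the fact that their expansion does not deteriorate as $r$ grows. Their degrees, however, are exponential in $r$.

The natural graphs of \emph{bounded} degree on the same sets are the Schreier graphs of a few matrices, and all of these are covered by Cayley graphs of $SL_d(\OO_r)$. Over finite fields, two random matrices give an expander \cite{BG08a,BGGT15}. When the residue field is fixed and $r\to\infty$, a random pair is a Haar random pair in the compact group $SL_d(\OO)$. We then face the $p$-adic form of an old problem, raised for $SU(2)$ in \cite{GJS99}: how fast do generic elements of a compact simple group equidistribute?

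The difficulty is as follows. A word of length $\ell$ is a polynomial of degree about $\ell$ in the generators. Over a large field it rarely vanishes. Modulo $p^\ell$, its degree alone does not prevent it from vanishing on a fixed proportion of all pairs. Bounding the words one at a time therefore separates them only modulo $p^{C\ell^2}$, as in the theorem of Kaloshin and Rodnianski for rotations \cite{KR01}. Mixing at the optimal rate calls for separation modulo $p^{C\ell}$.

In this paper we show that random generators mix at the optimal rate, up to a constant factor.

\subsection{The setting}\label{sec:1.1}

Throughout, $p$ is a fixed prime, $\OO$ is the ring of integers of a finite extension of $\Q_p$, $\mathfrak p$ is its maximal ideal, and $\OO_r=\OO/\mathfrak p^r$. We assume that $d\ge3$, or that $d=2$ and $\OO=\Z_p$. We put $G=SL_d(\OO)$ and fix $k\ge2$.

A tuple $\bg=(g_1,\dots,g_k)\in G^k$ is \textbf{generating} if it generates a dense subgroup. These tuples form a nonempty open set (Section~\ref{sec:6}), and ``almost every'' refers to Haar measure. The \textbf{lazy random walk} of $\bg$ has step distribution
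\[
\mu_\bg=\tfrac12\delta_1+\tfrac1{4k}\sum_{i=1}^k\bigl(\delta_{g_i}+\delta_{g_i^{-1}}\bigr).
\]
On a finite transitive $G$-set, its \textbf{mixing time} $t_{\rm mix}(\varepsilon)$ is the least number of steps after which the walk, from any starting point, is within $\varepsilon$ of uniform in total variation. As in \cite{Lav26}, the \textbf{level} $\mathcal X_n(\OO_r)$ is the set of free submodules of rank $n$ in $\OO_r^{\,d}$.

\subsection{Main results}\label{sec:1.2}

\begin{restate}{Theorem}{thm:main}[logarithmic mixing]
For every $\varepsilon>0$ there is $C=C(\OO,d,k,\varepsilon)$ such that for almost every generating $\bg\in G^k$, the lazy random walk of $\bg$ on $SL_d(\OO_r)$ satisfies
\[
t_{\rm mix}(\varepsilon)\le Cr\qquad\text{for all sufficiently large }r.
\]
In particular, a uniformly random generating $k$-tuple of $SL_d(\OO_r)$ satisfies this bound with probability tending to $1$ as $r\to\infty$.
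\end{restate}

\begin{restate}{Corollary}{cor:levels}[the levels of the geometry]
For almost every generating $\bg\in G^k$ and every $1\le n\le d-1$, the $2k$-regular Schreier graph of $\bg$ on $\mathcal X_n(\OO_r)$ has $t_{\rm mix}(1/4)=\Theta(\log|\mathcal X_n(\OO_r)|)$ as $r\to\infty$, with constants depending only on $\OO$, $d$ and $k$.
\end{restate}

The main step of the proof involves no group. It says that if many polynomials are separated by their terms of low order, then evaluation at a random point retains a linear amount of entropy at linear precision. Here $\fm=(p,X_1,\dots,X_D)$, and logarithms are to base $p$.

\begin{restate}{Theorem}{thm:proj}[projection theorem]
Fix $D,m\ge1$ and $c>0$, put $\eta=\min\bigl(\frac c4,\frac1{4000D}\bigr)$, and let $\ell$ be sufficiently large. Let $f$ be a finitely supported random element of $\Z_p[X_1,\dots,X_D]^m$ of degree at most $\ell^2$. Suppose that two independent copies of $f$ are congruent modulo $\fm^{\lceil\ell^{2/3}\rceil}$ with probability at most $p^{-c\ell}$. Then
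\[
H\bigl(f(x)\bmod p^\ell\bigr)\ge\eta\ell/2
\]
for all $x\in(p\Z_p)^D$ outside a set of relative measure at most $2\ell^{-2}$.
\end{restate}

We verify the hypothesis for random words in Theorem~\ref{thm:disc}. The passage from entropy to mixing is deterministic.

\begin{restate}{Theorem}{thm:crit}[entropy criterion]
Let $0<c\le1$ and $\varepsilon>0$. There is $C=C(G,c,\varepsilon)$ with the following property. If $\bg$ is generating and $H(\mu_\bg^{*\ell}\bmod p^\ell)\ge c\ell$ for all large $\ell$, then its walk on $SL_d(\OO/p^r)$ has $t_{\rm mix}(\varepsilon)\le Cr$ for all large $r$.
\end{restate}

We do not prove that these graphs are expanders. That statement is stronger than logarithmic mixing in total variation, and it remains open (Remark~\ref{rem:gap}).

\subsection{Relation to previous work}\label{sec:1.3}

For generators with algebraic entries, expansion modulo prime powers was developed by Bourgain and Gamburd \cite{BG08b}, Bourgain and Varj\'u \cite{BV12}, and Salehi Golsefidy \cite{SG17}. These works separate words by their heights, and so concern a countable set of tuples. For arbitrary generators, the Solovay--Kitaev method and its variants bound the diameter and the mixing time by powers of $r$ \cite{GS04,Din06,Var13,Bra14}. As far as we know, no linear bound on the mixing time was available for any fixed number of random generators. The recent uniform expansion theorem of Becker and Breuillard \cite{BB26} concerns finite fields.

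Several ideas in the proof are borrowed. Lifting curves to a jet space and placing them on a hypersurface is the method of Ellenberg, Solymosi and Zahl for counting tangencies \cite{ESZ16,Zah18}, and Zahl \cite{Zah23} gave a metric version over $\mathbb R$. In those works the order of tangency is fixed, whereas we need it to grow. Section~\ref{sec:4} follows Shalom's idea of deriving expansion from a matrix group over a polynomial ring \cite{Sha99}, and uses theorems of Selberg and Gasch\"utz. Section~\ref{sec:5} is an entropy version of the Bourgain--Gamburd scheme. It combines Solovay--Kitaev commutators, scale-by-scale entropy as in Hochman \cite{Hoc14}, the entropic Ruzsa inequality for dependent variables \cite{GMT23}, and the multiplicity argument of Sarnak and Xue \cite{SX91}.

\subsection{Organization}\label{sec:1.4}

Section~\ref{sec:2} collects notation and standard facts. Section~\ref{sec:3} proves the projection theorem, and Section~\ref{sec:4} shows that it applies to random words. Section~\ref{sec:5} proves the entropy criterion. These three sections are independent of one another, and Section~\ref{sec:6} combines them.

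\section{Preliminaries}\label{sec:2}

\emph{Valuations.} A \textbf{valued field} is a field $K\supseteq\Q_p$ with a real valuation $v$ extending that of $\Q_p$, where $v(p)=1$. For a polynomial over $K$, or a vector of polynomials, $v$ denotes the least valuation of a coefficient. By Gauss's lemma this makes fields of rational functions over $K$ into valued fields. For $x\in\Z_p^D$ and an integer $\alpha\ge0$ we put
\[
v_{x,\alpha}(f)=v\bigl(f(x+p^\alpha U)\bigr)=\min_\beta\bigl(v(c_\beta)+\alpha|\beta|\bigr),\qquad\text{where } f=\sum_\beta c_\beta(X-x)^\beta .
\]
This depends only on $x$ modulo $p^\alpha$, and it is concave and nondecreasing in $\alpha$. If $f$ has coefficients in $\Z_p$ and $x\in(p\Z_p)^D$, then $v_{x,1}(f)$ is the $\fm$-adic order $\operatorname{ord}f$, and
\begin{equation}\label{eq:ord}
v_{x,\alpha}(f)\le\alpha\operatorname{ord}f\qquad(\alpha\ge1).
\end{equation}
The Hasse derivatives $\partial_i^{[j]}=\partial_i^{\,j}/j!$ preserve integrality of coefficients.

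\emph{The group.} Let $G_j$ be the kernel of $G\to SL_d(\OO/p^j)$, let $\fg=\mathfrak{sl}_d(\OO)$, and let $N$ be the rank of $\fg$ over $\Z_p$. Then $|G_j/G_{j+1}|\le p^N$ for all $j\ge0$. The \textbf{depth} of $y\ne1$ is the largest $j$ with $y\in G_j$. We write $e_{ij}(\cdot)$ for elementary matrices, and $\bG(R)=SL_d(\OO\otimes_{\Z_p}R)$ for a $\Z_p$-algebra $R$. This is a smooth group scheme over $\Z_p$.

\emph{Entropy.} All logarithms are to base $p$, and $H$ is Shannon entropy. For a random element $Y$ of $G$ put $H_j(Y)=H(YG_j)$, and $H_{i,j}(Y)=H(YG_j\mid YG_i)=H_j(Y)-H_i(Y)$ for $i\le j$. Conditioning on one factor shows that
\begin{equation}\label{eq:mono}
H_{i,j}(YY')\ge\max\bigl(H_{i,j}(Y),H_{i,j}(Y')\bigr)\qquad\text{for independent }Y,Y'.
\end{equation}

The following results are classical.

\begin{fact}\label{fact}
\begin{enumerate}
\item For $1\le t\le j$, the map $y\mapsto p^{-j}(y-1)$ is a $G$-equivariant isomorphism $G_j/G_{j+t}\cong\fg/p^t\fg$. For $j\ge2$, taking $p$-th powers gives an isomorphism $G_j/G_{j+1}\to G_{j+1}/G_{j+2}$. Also $[G_i,G_j]\subseteq G_{i+j}$.
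\item (Hensel) Suppose that a morphism of smooth $\Z_p$-schemes has bijective differential at an $\F_p$-point. Then for every finite local $\Z_p$-algebra $R$ with residue field $\F_p$, it maps the $R$-points above that point bijectively onto the $R$-points above its image.
\item (Selberg; see \cite[\S4.4]{Lub94}) There is an absolute constant $C_0$ such that in every unitary representation of $SL_2(\Z/p^\sigma)$, the distance from a vector $\xi$ to the invariant vectors is at most $C_0\max_s\lVert s\xi-\xi\rVert$, where $s\in\{e_{12}(1),e_{21}(1)\}$.
\item (Gasch\"utz \cite{Gas55}) If a finite group is generated by $k$ elements, then every generating $k$-tuple of a quotient lifts to a generating $k$-tuple of the group.
\item (Schnirelmann) If $J\subseteq\mathbb N$ satisfies $|J\cap[1,n]|\ge c_1n$ for all $1\le n\le n_0$, where $c_1>0$, then every $n\in[1,n_0]$ is a sum of at most $b(c_1)$ elements of $J$.
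\end{enumerate}
\end{fact}

\section{Tangencies and the projection theorem}\label{sec:3}

In this section $D$ is fixed, $\ell$ is large, and $\lambda=1+2\log\ell$. We first show that two typical members of a family of polynomials cannot be tangent to high order in a region which contains much of the family. We then show that a loss of entropy would create such a tangency.

\subsection{Two lemmas on polynomials}\label{sec:3.1}

\begin{lemma}[local constancy]\label{lem:const}
Let $K$ be a valued field, let $0\ne R\in K[X_1,\dots,X_D]$ have degree at most $M$ in each variable, and let $\Delta\ge1$. For all $x\in\Z_p^D$ outside a set of measure at most $DMp^{-\Delta/2}$, the polynomial $Q(U)=R(x+p^\Delta U)$ satisfies
\[
v\bigl(Q-Q(0)\bigr)\ge v(Q)+\Delta/2 .
\]
\end{lemma}

\begin{proof}
Fix $i$ and the coordinates $x_j$, $j\ne i$. Substitute $X_j=x_j+p^\Delta U_j$ for $j\ne i$, and factor $R$ as a polynomial in $X_i$ over a valued algebraic closure of $K(U_j:j\ne i)$. For each of its at most $M$ roots $\zeta$, the set of $x_i\in\Z_p$ with $v(x_i-\zeta)\ge\Delta/2$ has measure at most $p^{-\Delta/2}$. For $x_i$ outside these sets,
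\[
Q=Q|_{U_i=0}\cdot\prod_\zeta\Bigl(1+\frac{p^\Delta}{x_i-\zeta}\,U_i\Bigr).
\]
Hence every coefficient of a monomial involving $U_i$ has valuation at least $v(Q)+\Delta/2$. Now take the union of the excluded sets over $i$.
\end{proof}

\begin{definition*}[flat polynomials]
Let $1\le s\le\ell$. A polynomial $h=\sum c_\beta U^\beta\in\Z_p[U_1,\dots,U_D]$ of degree at most $\ell^2$ is \textbf{$s$-flat} if $v(h)=0$, and $v(c_\beta)>D\lambda$ whenever $\max_j\beta_j<s$.
\end{definition*}

The next lemma says that a flat polynomial has $s$ quantitatively independent derivatives. It is important that the loss does not grow with $s$.

\begin{lemma}[independence of derivatives]\label{lem:flat}
If $h$ is $s$-flat, there is an index $i$ such that for every valued field $K$ and all $b_1,\dots,b_s\in K$,
\[
v\Bigl(\sum_{j=1}^s b_j\,\partial_i^{[j]}h\Bigr)\le\min_jv(b_j)+(D+1)\lambda .
\]
\end{lemma}

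\begin{proof}
By Legendre's formula, $\vartheta(n)=\frac n{p-1}-v(n!)$ lies in $[0,\lambda]$ for $0\le n\le\ell^2$. Put $\vartheta(\beta)=\sum_j\vartheta(\beta_j)$. On Laurent polynomials in $z_1,\dots,z_D$ consider the valuation
\[
w\Bigl(\sum a_\beta z^\beta\Bigr)=\min_\beta\Bigl(v(a_\beta)-\frac{\beta_1+\dots+\beta_D}{p-1}\Bigr),
\]
and call an exponent dominant if it attains the minimum. By Gauss's lemma $w$ is additive on products, and so is the largest $i$-th coordinate of a dominant exponent.

Let $\hat h=\sum\beta!\,c_\beta z^\beta$. Then $w(\hat h)=\min_\beta(v(c_\beta)-\vartheta(\beta))\le0$. A dominant exponent $\beta$ of $\hat h$ therefore has $v(c_\beta)\le D\lambda$, so $\beta_i\ge s$ for some $i$. Fix this $i$.

We may assume that some $b_j\ne0$. Let $B=\sum_j(b_j/j!)\,z_i^{-j}$, so that $w(B)\le\min_jv(b_j)+\lambda$. The product $B\hat h$ has a dominant exponent $\gamma$ with $\gamma_i\ge s-s=0$, and the other coordinates of $\gamma$ are nonnegative as well. The coefficient of $z^\gamma$ in $B\hat h$ is $\gamma!\,a_\gamma$, where $a_\gamma$ is the coefficient of $U^\gamma$ in $\sum_jb_j\partial_i^{[j]}h$. Hence
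\[
v(a_\gamma)=w(B)+w(\hat h)+\vartheta(\gamma)\le\min_jv(b_j)+\lambda+D\lambda.\qedhere
\]
\end{proof}

\subsection{Tangencies of high order}\label{sec:3.2}

\begin{proposition}[tangencies]\label{prop:tan}
Let $\nu$ be a finitely supported probability measure on polynomials in $\Q_p[X_1,\dots,X_D]$ of degree at most $\ell^2$. Let $1\le s\le\ell$, $\Delta\ge\log^3\ell$ and $\tau$ be integers. There is a set of \textbf{exceptional} pairs $(f,x)\in\operatorname{supp}\nu\times\Z_p^D$, of $(\nu\times\mathrm{Haar})$-measure at most $p^{-\Delta/10}$, with the following property. If $(f,x)$ and $(f',x)$ are not exceptional and $h(U)=p^{-\tau}(f'-f)(x+p^\Delta U)$ is $s$-flat, then
\[
\nu\{f'':v_{x,\Delta}(f''-f)\ge\tau\}<p^{-s\Delta/10}.
\]
\end{proposition}

\begin{proof}
Call the set in the last display the box of $(f,x)$.

\emph{The sample.} Draw $L=\lceil p^{s\Delta/5}\rceil$ polynomials independently from $\nu$. A box of mass at least $p^{-s\Delta/10}$ misses the sample with probability at most $\exp(-p^{\Delta/10})$. We can therefore fix a sample for which the pairs $(f,x)$ whose box has such mass and misses the sample have measure at most $\exp(-p^{\Delta/10})$. Declare these pairs exceptional.

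\emph{The auxiliary polynomials.} Put $b=\lceil2^{D+1}p^{\Delta/5}\rceil$ and $E=sb\ell^2$. For each $i\le D$ there is a nonzero $P_i\in\Q_p[X,y_0,\dots,y_{s-1}]$, of degree at most $E$ in each $X_j$ and at most $b$ in each $y_j$, such that
\begin{equation}\label{eq:ode}
P_i\bigl(X,f,\partial_i^{[1]}f,\dots,\partial_i^{[s-1]}f\bigr)=0\qquad\text{for every $f$ in the sample.}
\end{equation}
Indeed, there are $(E+1)^D(b+1)^s$ unknown coefficients and at most $L(2E+1)^D$ linear conditions, and $(b+1)^s>2^DL$.

For any $f$ in the support of $\nu$, let $R_{i,f}$ be obtained from $P_i$ by the substitution
\[
y_j=\partial_i^{[j]}f(X)+p^{\tau-j\Delta}Z_j\qquad(0\le j<s).
\]
It is a nonzero polynomial in $X$ over the valued field $\Q_p(Z_0,\dots,Z_{s-1})$, of degree at most $2E$ in each variable. Declare $(f,x)$ exceptional also if the conclusion of Lemma~\ref{lem:const} fails at $x$ for some $R_{i,f}$. For large $\ell$, the exceptional pairs have total measure at most
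\[
\exp(-p^{\Delta/10})+2D^2Ep^{-\Delta/2}\le p^{-\Delta/10}.
\]

\emph{The box misses the sample.} Let $f,f',x,h$ be as in the statement. Take $i$ from Lemma~\ref{lem:flat}, and write $h_j=\partial_i^{[j]}h$ and $\mathbf h=(h_0,\dots,h_{s-1})$. Put
\[
Q(U,Z)=R_{i,f}(x+p^\Delta U),\qquad Q'(U,Z)=R_{i,f'}(x+p^\Delta U),\qquad Q_0(Z)=Q(0,Z),
\]
and multiply $P_i$ by a scalar so that $v(Q)=0$. We have
\[
Q'(U,Z)=Q\bigl(U,Z+\mathbf h(U)\bigr).
\]
This substitution is an automorphism of $\Z_p[U,Z]$, so it preserves $v$, and $v(Q')=0$. As neither pair is exceptional, $Q-Q_0$, $\partial Q/\partial U_i$ and $\partial Q'/\partial U_i$ all have valuation at least $\Delta/2$. The chain rule now gives
\[
v\Bigl(\sum_{j=0}^{s-1}(j+1)\,\frac{\partial Q_0}{\partial Z_j}\;h_{j+1}(U)\Bigr)\ge\Delta/2 .
\]
By Lemma~\ref{lem:flat} over $K=\Q_p(Z)$, we get $v(\partial Q_0/\partial Z_j)\ge\Delta/2-(D+2)\lambda$ for all $j$. Every nonconstant coefficient of $Q_0$ thus has valuation at least $\Delta/2-(D+2)\lambda-\log b$, which is positive for large $\ell$. Since $v(Q_0)=0$, the constant term is a unit, and $Q_0$ has no zero in $\Z_p^s$.

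Suppose that a sampled $f''$ lies in the box of $(f,x)$. Then $h''(U)=p^{-\tau}(f''-f)(x+p^\Delta U)$ has coefficients in $\Z_p$, and by \eqref{eq:ode} the point $(\partial_i^{[j]}h''(0))_{j<s}\in\Z_p^s$ is a zero of $Q_0$, a contradiction. So the box misses the sample. As $(f,x)$ is not exceptional, its mass is less than $p^{-s\Delta/10}$.
\end{proof}

\subsection{The projection theorem}\label{sec:3.3}

\begin{theorem}[projection theorem]\label{thm:proj}
Fix $D,m\ge1$ and $c>0$, put $\eta=\min\bigl(\frac c4,\frac1{4000D}\bigr)$, and let $\ell$ be sufficiently large. Let $f$ be a finitely supported random element of $\Z_p[X_1,\dots,X_D]^m$ of degree at most $\ell^2$. Suppose that two independent copies of $f$ are congruent modulo $\fm^{\lceil\ell^{2/3}\rceil}$ with probability at most $p^{-c\ell}$. Then
\[
H\bigl(f(x)\bmod p^\ell\bigr)\ge\eta\ell/2
\]
for all $x\in(p\Z_p)^D$ outside a set of relative measure at most $2\ell^{-2}$.
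\end{theorem}

\begin{proof}
Let $\nu$ be the law of $f$, let $x$ be uniform in $(p\Z_p)^D$ and independent of $f$, and put
\[
\mathcal C_\tau=\{f'':f''(x)\equiv f(x)\bmod p^\tau\}.
\]
For fixed $x$, the entropy in question is the expectation of $-\log\nu(\mathcal C_\ell)$. By Markov's inequality it suffices to prove that
\begin{equation}\label{eq:goal}
\PP\bigl(\nu(\mathcal C_\ell)\ge p^{-\eta\ell}\bigr)\le\ell^{-2}.
\end{equation}

\emph{Choosing the precision.} Suppose that $\nu(\mathcal C_\ell)\ge p^{-\eta\ell}$, and let the integer $\sigma\in[0,\ell]$ maximize $p^{2\eta\sigma}\nu(\mathcal C_\sigma)$. The maximum is at least $p^{\eta\ell}$, so $\sigma\ge\ell/2$, and
\begin{equation}\label{eq:heavy}
\nu(\mathcal C_\tau)\le p^{2\eta(\sigma-\tau)}\,\nu(\mathcal C_\sigma)\qquad(0\le\tau\le\sigma).
\end{equation}
We now fix an integer $\sigma\in[\ell/2,\ell]$ and show that \eqref{eq:heavy} has probability $O(\ell^{-4})$. Summing over $\sigma$ then gives \eqref{eq:goal}.

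Given $(f,x)$, draw $f'$ from $\nu$ conditioned on $\mathcal C_\sigma$. Then $(f',x)$ has the same law as $(f,x)$. For integers $\alpha,\Delta\in[1,\ell]$ and $\tau_0,\tau\in[0,\ell]$, put
\[
\Pi=\{f'':v_{x,\alpha}(f''-f)\ge\tau_0\},\qquad
\Pi^+=\{f''\in\Pi:v_{x,\alpha+\Delta}(f''-f)\ge\tau\}.
\]

\emph{Three rare events.} We discard the following events.
\begin{enumerate}[label=(\alph*)]
\item \eqref{eq:heavy} holds and $\operatorname{ord}(f'-f)\ge\ell^{2/3}$. Under \eqref{eq:heavy}, $\nu(\mathcal C_\sigma)\ge p^{-2\eta\ell}$. So this event has probability at most $p^{2\eta\ell}p^{-c\ell}\le p^{-c\ell/2}$.
\item For some $(\alpha,\Delta,\tau_0,\tau)$ we have $f'\in\Pi^+$ and $\nu(\Pi^+)<\ell^{-8}\nu(\mathcal C_\sigma)$. Conditioning on $(f,x)$ shows that this has probability at most $(\ell+1)^4\ell^{-8}$.
\item One of $f,f'$ is exceptional, in the following sense. Fix $(\alpha,\Delta,\tau_0,\tau)$ with $\Delta\ge\log^3\ell$, an integer $1\le s\le\ell$, and one of the $m$ components. Write $x=x_0+p^\alpha\tilde x$, with $x_0$ in a fixed set of representatives modulo $p^\alpha$. The possible sets $\Pi$ form a partition which depends only on $x_0$. For each $x_0$ and each part, apply Proposition~\ref{prop:tan} to the law of the chosen component of $f''(x_0+p^\alpha X)$, where $f''$ has law $\nu$ conditioned on the part. Given $x_0$, the point $\tilde x$ is uniform in $\Z_p^D$. So each of $f,f'$ gives an exceptional pair with $\tilde x$, in its own part, with probability at most $p^{-\Delta/10}$. The union over all $O(\ell^5)$ choices has probability $O(\ell^{-4})$.
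\end{enumerate}
It remains to derive a contradiction from \eqref{eq:heavy} when none of (a), (b), (c) occurs.

\emph{Choosing the radius.} Write $v_\alpha=v_{x,\alpha}(f'-f)$. Since $f'\in\mathcal C_\sigma$ and the coefficients are integral, $v_\sigma\ge\sigma$. Let $\alpha^*\le\sigma$ be the least positive integer with $v_{\alpha^*}\ge\sigma$. By \eqref{eq:ord} and the failure of (a), $\alpha^*\ge\ell^{1/3}/2$. The function
\[
\varphi(t)=\sigma-v_{\alpha^*-t}\qquad(0\le t<\alpha^*)
\]
is convex, with $\varphi(0)\le0$, $\varphi(1)\ge1$ and $\varphi\le\ell$. Hence, for $t\ge1$,
\begin{equation}\label{eq:convex}
\varphi(t)\ge t,\qquad\varphi(2t)-\varphi(t)\ge\varphi(t)
\end{equation}
whenever these values are defined.

Let $t_i=3^i\lceil\log^3\ell\rceil$, and let $i_1$ be the last index with $t_{i_1}<\alpha^*$. For large $\ell$ we have $3^{i_1}\ge\ell^{0.3}$, so $81^{i_1}>\ell$. Therefore some $\Delta=t_i$ with $i<i_1$ satisfies $\varphi(3\Delta)\le81\varphi(\Delta)$. Choose
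\[
\alpha=\alpha^*-3\Delta,\qquad\tau_0=v_\alpha,\qquad\tau=v_{\alpha+\Delta},\qquad s=\Bigl\lceil\frac{\varphi(\Delta)}{2D\Delta}\Bigr\rceil .
\]
These parameters lie in the ranges above, and $f'\in\Pi^+$.

\emph{The tangency.} Choose a component $h=\sum c_\beta U^\beta$ of $p^{-\tau}(f'-f)(x+p^{\alpha+\Delta}U)$ with $v(h)=0$. By \eqref{eq:convex}, for every $\beta$,
\[
v(c_\beta)+\Delta|\beta|\ge v_{\alpha+2\Delta}-\tau=\varphi(2\Delta)-\varphi(\Delta)\ge\varphi(\Delta).
\]
If $\max_j\beta_j<s$ then $\Delta|\beta|<\varphi(\Delta)/2$, and so $v(c_\beta)>\varphi(\Delta)/2\ge\Delta/2>D\lambda$. Thus $h$ is $s$-flat. Since (c) fails, Proposition~\ref{prop:tan} gives
\begin{equation}\label{eq:small}
\nu(\Pi^+)<p^{-s\Delta/10}\,\nu(\Pi).
\end{equation}

On the other hand $\Pi\subseteq\mathcal C_{\tau_0}$, and $\sigma-\tau_0=\varphi(3\Delta)\le162\,Ds\Delta$. By \eqref{eq:heavy} and the failure of (b),
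\[
\nu(\Pi)\le p^{324\eta Ds\Delta}\,\nu(\mathcal C_\sigma)\le\ell^8\,p^{0.081\,s\Delta}\,\nu(\Pi^+).
\]
As $\Delta\ge\log^3\ell$, this contradicts \eqref{eq:small} for large $\ell$.
\end{proof}

\begin{remark}[dependence on the ring]
The spectra in \cite{Lav26} do not distinguish $\Z/p^r$ from $\F_p[t]/(t^r)$, but Theorem~\ref{thm:proj} is false over $\F_p[[t]]$. Take $f=h^{p^i}$, where $p^i\asymp\ell^{1/10}$ and $h\in\F_p[t,X]$ is uniform of degree less than $\lceil\sqrt\ell\,\rceil$ in each variable. The hypotheses hold, but $f(x)\in\F_p[[t^{p^i}]]$ has entropy $O(\ell^{9/10})$ modulo $t^\ell$. We do not know whether Theorem~\ref{thm:main} holds in positive characteristic.
\end{remark}

\section{Random words on a residue class}\label{sec:4}

Let $F_k$ be the free group and $\mu$ the step distribution of its lazy random walk. Fix $(\gamma_1,\dots,\gamma_k)\in G^k$ whose reduction $\bar\gamma$ generates $\bG(\F_p)=G/G_1$.

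The module $\fg$ has a $\Z_p$-basis $B_1,\dots,B_N$ of matrices of square zero. To get one, multiply a $\Z_p$-basis of $\OO$ by the off-diagonal matrix units and by the $d-1$ diagonal blocks $\bigl(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\bigr)$. With $D=kN$ variables $X_{ij}$, put
\begin{equation}\label{eq:chart}
\bg(X)=\Bigl(\gamma_i\prod_{j=1}^N(1+X_{ij}B_j)\Bigr)_{i\le k},\qquad f_w(X)=w(\bg(X))\quad(w\in F_k).
\end{equation}
By Fact~\ref{fact}(2), $x\mapsto\bg(x)$ maps $(p\Z_p)^D$ bijectively onto the residue class of $\bar\gamma$ in $G^k$, and preserves normalized Haar measure. Using a basis of $\OO$, we regard $f_w$ as a vector of polynomials over $\Z_p$. Its degree is at most $N|w|$.

We shall show that random words give different polynomials already at order $O(\sqrt\ell)$. We prove this on one special curve of tuples, and then move that curve into the given residue class.

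\subsection{A special curve}\label{sec:4.1}

\begin{lemma}\label{lem:pair}
There are $u(T),u'\in SL_d(\Z[T])$, with $u'$ constant, which generate a group containing $SL_d(\Z)$ and $e_{12}(T)$. If $\OO=\Z_p[\theta]$, then $(u(\theta),u')$ is a generating pair of $G$.
\end{lemma}

\begin{proof}
On the standard basis let $ue_i=e_{i+1}$ for $i<d$ and $ue_d=(-1)^{d-1}e_1+Te_d$, and let $u'=e_{1d}(1)$. Conjugating $u'$ repeatedly by $u$ gives $e_{21}(\pm1),e_{32}(\pm1),\dots,e_{d,d-1}(\pm1)$. Together with $u'$, these generate $SL_d(\Z)$. Since $u(T)=u(0)\,e_{d-1,d}(T)$, the group contains all the $e_{ij}(T)$. If $d\ge3$, commutators give all of $e_{ij}(\Z[T])$, and the last assertion follows because $G$ is generated by elementary matrices. If $\OO=\Z_p$, then $SL_d(\Z)$ is already dense.
\end{proof}

The ring of integers of a $p$-adic field is monogenic, so we may fix such a $\theta$. For $\sigma\ge1$ put
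\[
R_\sigma=(\Z/p^\sigma)[t]/(t^\sigma),\qquad\Gamma_\sigma=\bG(R_\sigma),\qquad B=e_{12}(\theta+t)\in\Gamma_\sigma .
\]
The point of the next lemma is the exponent $\sigma^2$.

\begin{lemma}[expansion of small sets]\label{lem:iso}
There is $\varepsilon_0>0$ such that for all large $\sigma$, every nonempty $A\subseteq\Gamma_\sigma$ with $|A|\le p^{\sigma^2/2}$ satisfies $|sA\setminus A|\ge\varepsilon_0|A|$ for some $s\in\{e_{12}(1),e_{21}(1),B\}$.
\end{lemma}

\begin{proof}
Suppose that all three inequalities fail. Let $\Lambda=SL_2(\Z/p^\sigma)$, placed in the upper left corner of $\Gamma_\sigma$. Let $A_1$ be the union of the cosets $\Lambda g$ more than half of which lie in $A$. Applying Fact~\ref{fact}(3) to the indicator function of $A$ gives $|A\triangle A_1|\le8C_0^2\varepsilon_0|A|$. For small $\varepsilon_0$ we thus have $0<|A_1|\le2|A|$ and $|B^{\pm1}A_1\setminus A_1|\le|A_1|/5$.

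Join each coset $\Lambda g$ to the cosets $\Lambda B^{\pm1}zg$, $z\in\Lambda$. This defines a $2|\Lambda|$-regular undirected multigraph, in which the cosets in $A_1$ induce a subgraph of average degree at least $\frac45\cdot2|\Lambda|$. Deleting vertices of small degree, we get a nonempty subgraph of minimum degree at least $\frac25\cdot2|\Lambda|$. Let $A_2\subseteq A_1$ be the union of its cosets.

Call $B^{\pm1}z$ a \emph{letter} if $z\in\Lambda$ and the entry $z_{21}$ is a unit. The proportion of $z$ for which $z_{21}$ is not a unit is $\frac1{p+1}\le\frac13$. So for each $g\in A_2$, at least $2|\Lambda|/15$ letters map $g$ into $A_2$. From a fixed $g\in A_2$ there are therefore at least $(2|\Lambda|/15)^n$ sequences of $n$ letters which end in $A_2$.

Let $n<\sigma$. In the product $B^{\pm1}z_n\cdots B^{\pm1}z_1$, the coefficient of $t^n$ has first row
\[
\pm\prod_{i=2}^n(z_i)_{21}\cdot\bigl((z_1)_{21},\,(z_1)_{22},\,0,\dots,0\bigr).
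\]
The product thus determines $(z_1)_{22}/(z_1)_{21}\in\Z/p^\sigma$, which leaves at most $2|\Lambda|p^{-\sigma}$ choices for the first letter. Removing that letter and repeating, we find that at most $(2|\Lambda|p^{-\sigma})^n$ sequences have a given product. With $n=\sigma-1$ we get $2|A|\ge|A_2|\ge(p^\sigma/15)^{\sigma-1}$, a contradiction for large $\sigma$.
\end{proof}

\subsection{Moving the curve}\label{sec:4.2}

\begin{lemma}\label{lem:move}
There is $L$, independent of $\sigma$, with the following property. For every $\sigma$ there is $\xi\in\bigl((p,t)R_\sigma\bigr)^D$ such that $e_{12}(1)$, $e_{21}(1)$ and $B$ are words of length at most $L$ in the tuple $\bg(\xi)\in\Gamma_\sigma^k$.
\end{lemma}

\begin{proof}
Let $J=\bG(\F_p[\epsilon]/(\epsilon^2))$, and let $\Phi$ be the quotient of $F_k$ by the intersection of the kernels of all homomorphisms $F_k\to J$. It is finite, and $\bar\gamma$ defines a surjection $\Phi\to\bG(\F_p)$. By Lemma~\ref{lem:pair}, the reduction $\bar u$ of $(u(\theta),u',1,\dots,1)$ generates $\bG(\F_p)$. By Fact~\ref{fact}(4) there is a $k$-tuple of words $\psi$ which generates $\Phi$ and satisfies $\psi(\bar\gamma)=\bar u$.

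In $\Phi$, the standard generators are words in $\psi$. So the word map $\psi\colon J^k\to J^k$ has a left inverse, and is bijective. Hence the differential of $\psi\colon\bG^k\to\bG^k$ at $\bar\gamma$ is bijective. Applying Fact~\ref{fact}(2) to $X\mapsto\psi(\bg(X))$, we find $\xi$ with
\[
\psi(\bg(\xi))=\bigl(u(\theta+t),u',1,\dots,1\bigr).
\]
The words $\psi$ do not depend on $\sigma$, and neither do the words provided by Lemma~\ref{lem:pair}.
\end{proof}

\begin{theorem}[separation at low order]\label{thm:disc}
There is $c>0$ such that for all large $\ell$, two independent words $w,w'$ of law $\mu^{*\ell}$ satisfy
\[
\PP\bigl(f_w\equiv f_{w'}\bmod\fm^{2\lceil\sqrt\ell\,\rceil}\bigr)\le p^{-c\ell}.
\]
\end{theorem}

\begin{proof}
Let $\sigma=\lceil\sqrt\ell\,\rceil$, take $\xi$ from Lemma~\ref{lem:move}, and let $\phi_n$ be the law on $\Gamma_\sigma$ of the $n$-th step of the lazy walk of $\bg(\xi)$. Since $(p,t)^{2\sigma}=0$ in $R_\sigma$, the congruence implies $f_w(\xi)=f_{w'}(\xi)$. Its probability is therefore at most $\lVert\phi_\ell\rVert_2^2$.

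Let $M=p^{\sigma^2/2}$, and let $\mathcal E$ be the Dirichlet form of this walk. By Lemmas~\ref{lem:iso} and \ref{lem:move}, every set $A$ with $|A|\le M$ has at least $\varepsilon_0|A|/L$ boundary edges. By Cheeger's inequality there is $c'>0$, independent of $\sigma$, such that $\mathcal E(\phi)\ge c'\lVert\phi\rVert_2^2$ for all $\phi\ge0$ supported on at most $M$ points.

Suppose that $\lVert\phi_n\rVert_2^2\ge4/M$. The function $\phi=(\phi_n-\frac14\lVert\phi_n\rVert_2^2)_+$ is then supported on at most $M$ points, and satisfies $\lVert\phi\rVert_2^2\ge\frac12\lVert\phi_n\rVert_2^2$ and $\mathcal E(\phi)\le\mathcal E(\phi_n)$. As the walk is lazy,
\[
\lVert\phi_{n+1}\rVert_2^2\le\lVert\phi_n\rVert_2^2-\mathcal E(\phi_n)\le(1-c'/2)\lVert\phi_n\rVert_2^2 .
\]
Hence $\lVert\phi_\ell\rVert_2^2\le\max\bigl(4p^{-\ell/2},(1-c'/2)^\ell\bigr)$.
\end{proof}

\section{From entropy to mixing}\label{sec:5}

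Throughout this section $\mu=\mu_\bg$ for a generating tuple $\bg$, and we assume that
\begin{equation}\label{eq:hyp}
H_j(\mu^{*j})\ge cj\qquad\text{for all large }j,
\end{equation}
where $0<c\le1$. Constants do not depend on $\bg$, but the meaning of ``large'' may.

\subsection{Commutators and defects}\label{sec:5.1}

\begin{lemma}\label{lem:lie}
There is an integer $a\ge2$, depending only on $G$, with the following properties.
\begin{enumerate}
\item For $\xi\in\fg\setminus p\fg$, the $\Z_p$-span of the conjugates of $\xi$ contains $p^a\fg$.
\item Let $z,y$ have depths $i,j\ge a$. Every set of representatives of $G/G_a$ contains $\gamma$ such that $[z,\gamma y\gamma^{-1}]$ has depth in $[i+j,\,i+j+a)$.
\item For $j>2a$, a continuous irreducible unitary representation $\pi$ of $G$ which is nontrivial on $G_j$ has dimension at least $p^{j-a}/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
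The $\Q_p$-Lie algebra $\fg\otimes\Q_p$ is simple, so $G$ acts on it irreducibly. By compactness of $\fg\setminus p\fg$ we can choose $a$ such that (1) holds, and such that for all $\xi,\xi'\in\fg\setminus p\fg$ some $\gamma$ has $[\xi',\gamma\xi\gamma^{-1}]\notin p^a\fg$. This gives (2), because the depth of $[z,y]$ is the exponent of the largest power of $p$ dividing $(z-1)(y-1)-(y-1)(z-1)$.

For (3), suppose that $\pi$ kills $e_{12}(p^{j-a})$. By (1) and Fact~\ref{fact}(1), its kernel then covers $G_j/G_{j+1}$ and all deeper layers, and so contains $G_j$, which is excluded. Hence $\pi(e_{12}(1))$ has an eigenvalue $\zeta$ of order $p^b$ with $b>j-a$. Conjugation by diagonal matrices shows that $\zeta^{u^2}$ is an eigenvalue for every $u\in\Z_p^\times$. There are at least $p^b/8$ such numbers.
\end{proof}

Fix $r$ and $\ell\ge r$, and let $X$ have law $\mu^{*\ell}$. The \textbf{defect} of a finitely supported random element $Y$ of $G$ is
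\[
\delta(Y)=H_r(X'YX'')-H_r(X),
\]
where $X',X''$ are copies of $X$, independent of each other and of $Y$. In particular $\delta(y)$ is defined for a constant $y\in G$.

\begin{lemma}\label{lem:defect}
We have $\delta(Y)=\delta(Y^{-1})\ge0$, $H_r(Y)\le H_r(X)+\delta(Y)$, and $\sum_y\PP(Y=y)\,\delta(y)\le\delta(Y)$. For arbitrarily coupled $Y_1,Y_2$,
\[
\delta(Y_1Y_2)\le\delta(Y_1)+\delta(Y_2).
\]
\end{lemma}

\begin{proof}
The first assertions follow from the symmetry of $\mu$, from \eqref{eq:mono}, and from the concavity of entropy. For the last one, work modulo $G_r$, with $X,X',X''$ independent of each other and of $(Y_1,Y_2)$. The pair $(X'Y_1X^{-1},\,XY_2X'')$ has entropy at most $2H_r(X)+\delta(Y_1)+\delta(Y_2)$. It determines $X'Y_1Y_2X''$, and its entropy conditioned on $(X',Y_1,Y_2,X'')$ is $H_r(X)$. So its entropy is at least $2H_r(X)+\delta(Y_1Y_2)$.
\end{proof}

\subsection{Almost full entropy}\label{sec:5.2}

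\begin{proposition}\label{prop:full}
For every $\varepsilon>0$ there is an integer $C=C(G,c,\varepsilon)$ such that $H_r(\mu^{*Cr})\ge(1-5\varepsilon)Nr$ for all large $r$.
\end{proposition}

\begin{proof}
Let $r$ be large, $\ell\ge r$, and $X$, $\delta$ as above. Put
\[
\kappa=\delta(X)=H_r(\mu^{*3\ell})-H_r(\mu^{*\ell}).
\]
Call $Y$ \emph{cheap} if $\delta(Y)\le C'\kappa$ for a constant $C'$ depending only on $G,c,\varepsilon$. By Lemma~\ref{lem:defect}, a word of bounded length in cheap elements is cheap, however they are coupled. We construct a cheap element of almost full entropy. All the estimates are uniform in $\ell\ge r$.

\emph{Step 1: cheap constants of every depth.} For large $r$, the law of $X$ is nearly uniform modulo any fixed $G_j$. By Lemma~\ref{lem:defect} there is therefore a set $\Sigma$ of cheap representatives of $G/G_a$. Together with \eqref{eq:hyp} and \eqref{eq:mono}, near uniformity also gives $H_n(X)\ge cn$ for all $n\le r$. Let
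\[
I=\{i:a<i<r,\ H_{i,i+1}(X)\ge c/2\}.
\]
Then $a+1\in I$. Since $H_{i,i+1}\le N$, we have $|I\cap[0,n)|\ge\frac{cn}{2N}-a-1$ for $n\le r$. Hence there is $c_1=c_1(G,c)>0$ with
\begin{equation}\label{eq:dens}
|(I-a)\cap[1,n]|\ge c_1n\qquad(1\le n<r-a).
\end{equation}

For $i\in I$, let $X,\tilde X$ be conditionally independent copies given $XG_i$. By Fano's inequality, $X^{-1}\tilde X$ has depth exactly $i$ with probability bounded below. Its defect is at most $2\kappa$, so by Lemma~\ref{lem:defect} there is a cheap constant of depth $i$.

By \eqref{eq:dens} and Fact~\ref{fact}(5), every $n\in[1,r-a)$ is a sum of at most $b=b(c_1)$ elements of $I-a$. Iterated commutators of the corresponding constants, conjugated by elements of $\Sigma$ as in Lemma~\ref{lem:lie}(2), give a cheap constant of depth in $[n+a,\,n+2ab]$. A bounded number of $p$-th powers brings its depth to exactly $n+2ab$. Thus for every $j\in(2ab,r]$ there is a cheap constant $y_j$ of depth $j$.

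\emph{Step 2: some entropy at most depths.} For such $j$ and for $\gamma\in\Sigma$, the element $W_{j,\gamma}=X\gamma y_j\gamma^{-1}X^{-1}$ is cheap. Let $i\in I$. The coset $XG_i$ determines $W_{j,\gamma}G_{i+j}$. By Lemma~\ref{lem:lie}(2), $XG_i$ and the cosets $W_{j,\gamma}G_{i+j+a}$, $\gamma\in\Sigma$, together determine $XG_{i+1}$. Hence
\[
\frac c2\le H_{i,i+1}(X)\le\sum_{\gamma\in\Sigma}H\bigl(W_{j,\gamma}G_{i+j+a}\mid XG_i\bigr)\le\sum_{\gamma\in\Sigma}H_{i+j,\,i+j+a}(W_{j,\gamma}).
\]

By \eqref{eq:dens}, a given $n\in[\varepsilon r,r]$ lies in $I+j$ for a proportion at least $c_1\varepsilon/2$ of the $j\in(2ab,r]$. A random choice therefore gives a set $J$ of boundedly many such $j$ for which $I+J$ misses at most $2\varepsilon r$ integers of $[1,r]$. Let $Y$ be a product of independent copies of the $W_{j,\gamma}$, one for each $j\in J$ and $\gamma\in\Sigma$. It is cheap, and by \eqref{eq:mono},
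\begin{equation}\label{eq:some}
H_{n,n+a}(Y)\ge\frac c{2|\Sigma|}\qquad(n\in I+J).
\end{equation}

\emph{Step 3: saturation.} Fix $t>2a$ with $N(t-2a)-1\ge(1-\varepsilon)Nt$. Let $Y^*=Y_1X_1\cdots Y_MX_M$ be a product of independent copies of $Y$ and $X$. We claim that for a sufficiently large constant $M$,
\begin{equation}\label{eq:sat}
H_{n,n+t}(Y^*)\ge N(t-2a)-1\qquad(n\in I+J,\ n\ge t).
\end{equation}

Write $Y_i=z_i\zeta_i$, where $z_i$ is a fixed representative of $Y_iG_n$ and $\zeta_i\in G_n$. Condition on all the $z_i$ and $X_i$. This determines $Y^*G_n$. Up to a constant factor on the left, $Y^*$ is then the product of the independent elements $q_i^{-1}\zeta_iq_i$, where $q_i=X_iz_{i+1}X_{i+1}\cdots z_MX_M$. Modulo $G_{n+t}$ this is a sum of independent variables in $V=\fg/p^t\fg$. The left side of \eqref{eq:sat} is at least the expected entropy of this sum.

Let $\chi$ be a character of $V$ which is nontrivial on $p^{2a}V$. By \eqref{eq:some}, with probability bounded below, the conditional law of $\zeta_i$ in $V$ has two atoms of mass bounded below whose difference $\xi$ lies outside $p^aV$. By Lemma~\ref{lem:lie}(1), $\chi$ is nontrivial on some conjugate of $\xi$. Given all the $z$'s and $X_{i+1},\dots,X_M$, the element $q_i$ is nearly uniform modulo $G_t$. Reveal the pairs $(z_i,X_i)$ for $i=M,\dots,1$. At each step, with probability bounded below, the Fourier coefficient of the $i$-th summand at $\chi$ has modulus bounded away from $1$.

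The expected modulus of the Fourier coefficient of the sum at $\chi$ therefore tends to $0$ as $M\to\infty$, at a rate depending only on $G,c,t$. So for large $M$ the law of the sum is, with high probability, close to a law invariant under $p^{2a}V$. Such a law has entropy at least $N(t-2a)$, which proves \eqref{eq:sat}.

\emph{Conclusion.} Summing \eqref{eq:sat} over $t\le n\le r-t$ gives
\[
t\,H_r(Y^*)\ge(r-2\varepsilon r-2t)(1-\varepsilon)Nt .
\]
Since $Y^*$ is cheap, $H_r(X)\ge(1-4\varepsilon)Nr-C'\kappa$ for large $r$. Let $n_0=\lceil C'/\varepsilon\rceil$. The values of $\kappa$ for $\ell=3^ir$, $0\le i<n_0$, add up to at most $Nr$. For one of them $C'\kappa\le\varepsilon Nr$, and the proposition follows with $C=3^{n_0}$.
\end{proof}

\subsection{The criterion}\label{sec:5.3}

\begin{theorem}[entropy criterion]\label{thm:crit}
Let $0<c\le1$ and $\varepsilon>0$. There is $C=C(G,c,\varepsilon)$ with the following property. If $\bg$ is generating and $H(\mu_\bg^{*\ell}\bmod p^\ell)\ge c\ell$ for all large $\ell$, then its walk on $SL_d(\OO/p^r)$ has $t_{\rm mix}(\varepsilon)\le Cr$ for all large $r$.
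\end{theorem}

\begin{proof}
\emph{One scale.} By Proposition~\ref{prop:full} there is $C_1=C_1(G,c)$ such that $H_j(\mu^{*C_1j})\ge\log|G/G_j|-j/20$ for large $j$. Let $\rho$ be the density of $\mu^{*C_1j}$ on $G/G_j$ with respect to the uniform measure. Under $\mu^{*C_1j}$, the expectation of $\log\rho$ is at most $j/20$, and that of its negative part is at most $1$. So the event $\rho\le p^{j/10+2}$ has probability at least $1/2$. Let $\nu_j$ be $\mu^{*C_1j}$ conditioned on this event. Then $\mu^{*C_1j}\ge\frac12\nu_j$, and the density of $\nu_j$ on $G/G_j$ is at most $2p^{j/10+2}$.

Let $\pi$ be irreducible, trivial on $G_j$ and nontrivial on $G_{\lfloor j/2\rfloor}$. Plancherel's formula gives $\dim\pi\cdot\lVert\pi(\nu_j)\rVert^2\le2p^{j/10+2}$. By Lemma~\ref{lem:lie}(3), there is $j_*$ such that
\begin{equation}\label{eq:kill}
\lVert\pi(\nu_j)\rVert\le p^{-j/8}\qquad(j\ge j_*).
\end{equation}
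We enlarge $j_*$ so that $\sum_{j\ge j_*}p^{-Nj}\le\varepsilon^2/2$.

\emph{All scales.} Put $j_i=\lfloor r/2^i\rfloor$ for $i\ge0$. Run the walk for $r$ steps. Then, for each $i$ with $j_i\ge j_*$, run it for $M(i+1)$ further blocks of $C_1j_i$ steps. The total length is at most $(1+4MC_1)r$.

Each block at scale $i$ can be generated by tossing a fair coin, and drawing from $\nu_{j_i}$ on heads and from $2\mu^{*C_1j_i}-\nu_{j_i}$ on tails. Choose $M=M(N,\varepsilon)$ so that, with probability at least $1-\varepsilon/2$, every scale has at least $8N$ heads. This is possible because the probability of failure at scale $i$ decays exponentially in $M(i+1)$.

Condition on such an outcome of the coins, and let $\omega$ be the resulting law on $G/G_r$. It is a convolution of probability measures. If $j_i\ge j_*$ and $\pi$ is trivial on $G_{j_i}$ but not on $G_{j_{i+1}}$, then $\lVert\pi(\omega)\rVert\le p^{-Nj_i}$ by \eqref{eq:kill}. The squares of the dimensions of these $\pi$ add up to at most $p^{Nj_i}$. Every other nontrivial irreducible representation of $G/G_r$ factors through the fixed group $G/G_{j_*}$. For these, the first $r$ steps give $\lVert\pi(\omega)\rVert=o(1)$ as $r\to\infty$. Hence, for large $r$,
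\[
4\lVert\omega-\mathrm{unif}\rVert_{TV}^2\le\sum_{\pi\ne1}(\dim\pi)^2\lVert\pi(\omega)\rVert^2\le\sum_{j\ge j_*}p^{-Nj}+o(1)\le\varepsilon^2 .
\]
Averaging over the coins proves the theorem, with $C=1+4MC_1$.
\end{proof}

\section{Random Cayley and Schreier graphs}\label{sec:6}

By Fact~\ref{fact}(1), a closed subgroup of $G$ which surjects onto $G/G_3$ is all of $G$. So the generating tuples form an open set, which is nonempty by Lemma~\ref{lem:pair}.

\begin{theorem}[logarithmic mixing]\label{thm:main}
For every $\varepsilon>0$ there is $C=C(\OO,d,k,\varepsilon)$ such that for almost every generating $\bg\in G^k$, the lazy random walk of $\bg$ on $SL_d(\OO_r)$ satisfies
\[
t_{\rm mix}(\varepsilon)\le Cr\qquad\text{for all sufficiently large }r.
\]
In particular, a uniformly random generating $k$-tuple of $SL_d(\OO_r)$ satisfies this bound with probability tending to $1$ as $r\to\infty$.
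\end{theorem}

\begin{proof}
There are finitely many generating tuples $\bar\gamma$ of $G/G_1$, so it is enough to treat the residue class of one of them, parametrized by \eqref{eq:chart}. Let $w$ be the position of the lazy walk on $F_k$ after $\ell$ steps. For large $\ell$, the degree of $f_w$ is at most $N\ell\le\ell^2$, and $2\lceil\sqrt\ell\,\rceil\le\ell^{2/3}$. By Theorem~\ref{thm:disc}, Theorem~\ref{thm:proj} applies to $f_w$. It gives
\[
H\bigl(\mu_{\bg(x)}^{*\ell}\bmod p^\ell\bigr)\ge\eta\ell/2
\]
outside a set of $x$ of relative measure at most $2\ell^{-2}$, where $\eta>0$ does not depend on $\ell$ or $x$. By the Borel--Cantelli lemma, almost every $x$ satisfies this for all large $\ell$. If moreover $\bg(x)$ is generating, Theorem~\ref{thm:crit} gives $t_{\rm mix}(\varepsilon)\le Cr$ on $SL_d(\OO/p^r)$ for large $r$, and hence on its quotient $SL_d(\OO_r)$.

For large $r$, a tuple generates $SL_d(\OO_r)$ if and only if its lifts are generating. A uniform generating tuple of $SL_d(\OO_r)$ is thus the reduction of a Haar random generating tuple of $G$, which gives the last assertion.
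\end{proof}

\begin{corollary}[the levels of the geometry]\label{cor:levels}
For almost every generating $\bg\in G^k$ and every $1\le n\le d-1$, the $2k$-regular Schreier graph of $\bg$ on $\mathcal X_n(\OO_r)$ has $t_{\rm mix}(1/4)=\Theta(\log|\mathcal X_n(\OO_r)|)$ as $r\to\infty$, with constants depending only on $\OO$, $d$ and $k$.
\end{corollary}

\begin{proof}
The group $SL_d(\OO_r)$ acts transitively on $\mathcal X_n(\OO_r)$. This set has $\binom dn_q\,q^{(r-1)n(d-n)}$ elements, where $q=|\OO/\mathfrak p|$ \cite[Prop.~2.2]{LP25}, so $\log|\mathcal X_n(\OO_r)|=\Theta(r)$. The upper bound follows from Theorem~\ref{thm:main}. The lower bound holds because $\ell$ steps reach at most $(2k+1)^\ell$ vertices.
\end{proof}

\begin{remark}[expansion]\label{rem:gap}
A spectral gap independent of $r$ would force the walk of length $\ell$ to return to $G_\ell$ with exponentially small probability. Our estimate \eqref{eq:goal} allows a set of exceptional words which is small, but not exponentially small. Whether almost every generating pair of $SL_d(\Z_p)$ has a spectral gap therefore remains open.
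\end{remark}

\end{document}
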